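\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem*{introtheorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{A classification of the absolute Galois groups of complex two-dimensional local and semi-global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the birational anabelian problem for finite extensions of $\C((x,y))$ and of $\C((t))(x)$. We show that none of these fields is determined by its absolute Galois group, and we find exactly what the group determines: the homeomorphism type of the skeleton of a regular model, together with the genera of its vertices. In particular, $\C((x,y))$ and $\C((t))(x)$ have isomorphic absolute Galois groups.
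\end{abstract}

\maketitle

\section*{Introduction}

Birational anabelian geometry asks whether a field $F$ can be recovered from its absolute Galois group $G_F$, viewed as an abstract profinite group. The first positive answers were given for global fields by Neukirch and Uchida (\cite{neukirch}, \cite{uchida}), and for function fields of curves over number fields by Pop \cite{pop94}. Over an algebraically closed ground field the answer depends on the dimension. All function fields of complex curves have the same absolute Galois group, a free profinite group \cite{douady}. Bogomolov conjectured that from dimension two on, a function field can be recovered \cite{bogomolov}. This has been proven over the algebraic closure of a finite field (\cite{BT}, \cite{pop12}).

Besides function fields of surfaces, there are two other standard families of two-dimensional fields over $\C$. The \emph{local} fields are the finite extensions of $\C((x,y))=\Frac \C[[x,y]]$; they correspond to normal surface singularities. The \emph{semi-global} fields are the finite extensions of $\C((t))(x)$; they correspond to degenerating families of curves. Like function fields of surfaces, they have cohomological dimension two and many discrete valuations. Much is known about their Galois cohomology (see \cite{CTOP}), and Harbater and Stevenson showed that $G_{\C((x,y))}$ is quasi-free although it is not free \cite{HS}. For these fields the anabelian question has, to our knowledge, remained open.

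There is a reason to expect $G_F$ to retain at least the topology of the situation. The quotients of $G_F$ with restricted ramification are profinite completions of fundamental groups of graph manifolds. In the local case the unramified quotient comes from the link of the singularity, whose fundamental group detects smoothness \cite{mumford} and, with few exceptions, determines the weighted resolution graph \cite{neumann}.

It turns out that $G_F$ retains much less. Choose a regular model of $F$ whose reduced closed fiber has strict normal crossings, and label each vertex of the dual graph by the genus of the corresponding component. The \emph{skeleton} of $F$ is the smallest connected subgraph containing all cycles and all vertices of positive genus; it may be empty. Two skeleta are \emph{equivalent} if there is a homeomorphism between them that preserves the genus, where points that are not vertices have genus zero. Up to equivalence, the skeleton does not depend on the model.

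Our main result is the following (see Theorem~\ref{main} and its corollaries):

\begin{introtheorem*}
Let each of $F$ and $F'$ be a finite extension of $\C((x,y))$ or of $\C((t))(x)$. Then $G_F\cong G_{F'}$ if and only if the skeleta of $F$ and $F'$ are equivalent. In particular,
\[
G_{\C((x,y))}\cong G_{\C((t))(x)},
\]
and every such $F$ shares its absolute Galois group with infinitely many pairwise non-isomorphic finite extensions of $\C((x,y))$.
\end{introtheorem*}

Thus the anabelian question has a negative answer for every field in the two families. The group does not see self-intersection numbers, does not distinguish a smooth point from a rational singularity, and does not distinguish the local case from the semi-global case.

A quotient of exponent $N$ of a graph manifold group depends on the gluing data only modulo $N$. This observation underlies the examples of Funar and Hempel of distinct $3$-manifolds with the same profinite fundamental group (\cite{funar}, \cite{hempel}); by Wilkes's classification \cite{wilkes}, such coincidences among graph manifolds are exceptional. Our isomorphisms have a different origin, since they need not induce isomorphisms between quotients with restricted ramification. Using infinite sequences of blowups, we trade one difference of self-intersection numbers for infinitely many differences that tend to zero in $\wh\Z$. For the converse we recover decomposition groups from Brauer classes, adapting Neukirch's method \cite{neukirch}, and then read off the skeleton from the supports of these classes. Both parts use the absence of wild ramification, and we do not treat positive characteristic.

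\section{Models, curves, and fundamental groups}

Throughout, $F$ is a finite extension of $\C((x,y))$ or of $\C((t))(x)$, and $R$ is the integral closure in $F$ of $\C[[x,y]]$ or of $\C[[t]]$, respectively. Thus $R$ is a complete normal local domain with residue field $\C$; let $\fm$ be its maximal ideal. In this section we describe the quotients of $G_F$ with restricted ramification, and the blowups that will be used to compare them.

A \emph{model} of $F$ is a regular integral projective $R$-scheme $\X$ with function field $F$ whose reduced closed fiber $X$ is a strict normal crossings divisor. The fiber $X$ is connected. Models exist, the blowup of a model at a closed point is a model, and any two models have a common iterated blowup (see \cite{lipman} and \cite[Section~9.2]{liu}). Let $\Gamma(\X)$ be the dual graph of $X$. Blowing up a node of $X$ subdivides an edge of $\Gamma(\X)$, and blowing up any other closed point attaches a leaf. In both cases the new vertex has genus zero. So the skeleton is well defined up to equivalence, and the first Betti number of $\Gamma(\X)$ depends only on $F$.

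A valuation of $F$ is \emph{vertical} if it is defined by a component of the closed fiber of some model. A \emph{horizontal curve} is a prime divisor on $\X$ that is not contained in $X$; by taking strict transforms, these do not depend on $\X$. We write $\cD_F$ for the set of vertical valuations and $\cC_F$ for the set of horizontal curves.

\begin{lemma}\label{branches}
Every horizontal curve meets $X$ in exactly one point. For a closed point $Q\in X$, the horizontal curves through $Q$ are in bijection with the height one primes of $\wh\cO_{\X,Q}$ that do not contain $\fm$.
\end{lemma}

\begin{proof}
A horizontal curve is proper over $R$ with finite closed fiber. It is therefore finite over $R$, and is the spectrum of a complete local domain. So it meets $X$ in a single point $Q$, and its ideal stays prime in $\wh\cO_{\X,Q}$. Conversely, let $\mathfrak q$ be a height one prime of $\wh\cO_{\X,Q}$ not containing $\fm$. Then $\wh\cO_{\X,Q}/\mathfrak q$ has finite length modulo $\fm$, so it is finite over the complete ring $R$. By Nakayama's lemma it is a quotient of $\cO_{\X,Q}$, and the kernel defines a horizontal curve.
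\end{proof}

For a finite set $S\subset\cC_F$, let $G_S$ be the Galois group of the maximal extension of $F$ that is unramified at all horizontal curves outside $S$. Then $G_F=\varprojlim_S G_S$. For $T\subseteq S$, the kernel of $G_S\to G_T$ is topologically generated by the inertia groups of the curves in $S\smallsetminus T$. We call $(\X,S)$ a \emph{good pair} if $X\cup\bigcup_{C\in S}C$ is a strict normal crossings divisor. Given $\X$ and $S$, this can be achieved by blowing up closed points.

A \emph{marked graph} is a finite connected graph without loops in which each vertex $v$ carries a genus $g_v\ge 0$, an integer weight $e_v$, and a finite set of arrows. A \emph{flag} at $v$ is an arrow at $v$ or an end of an edge at $v$. A good pair has a marked graph $\Gamma(\X,S)$. Its underlying graph is $\Gamma(\X)$, the weights are the self-intersection numbers, and each $C\in S$ gives an arrow at the component that it meets.

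Given a marked graph $\Gamma$, choose a spanning tree, orient the edges, and order the flags at each vertex. The group $\pi(\Gamma)$ has the following generators: for each vertex $v$, elements $\gamma_v$ and $\sigma_{v,i},\tau_{v,i}$ ($1\le i\le g_v$), and an element $\mu_h$ for each flag $h$ at $v$; and for each edge $\varepsilon$, an element $\lambda_\varepsilon$. The relations say that $\gamma_v$ commutes with the other generators belonging to $v$, that $\lambda_\varepsilon=1$ for $\varepsilon$ in the spanning tree, and that
\begin{equation}\label{relations}
\gamma_v^{e_v}\prod_i[\sigma_{v,i},\tau_{v,i}]\prod_{h\text{ at }v}\mu_h=1,\qquad
\lambda_\varepsilon\mu_h\lambda_\varepsilon^{-1}=\gamma_w,\qquad
\lambda_\varepsilon\gamma_v\lambda_\varepsilon^{-1}=\mu_{h'}.
\end{equation}
In the last two relations, $\varepsilon$ goes from $v$ to $w$ and has ends $h$ and $h'$. This is the usual presentation of the fundamental group of the plumbed $3$-manifold of $\Gamma$, which has one boundary torus for each arrow (\cite{mumford}, \cite{neumann}). The next statement is the formal version of Mumford's computation; compare \cite{GM}.

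\begin{proposition}\label{plumbing}
Let $(\X,S)$ be a good pair. Then $G_S$ is isomorphic to the profinite completion of $\pi(\Gamma(\X,S))$, in such a way that the inertia groups of each $C\in S$ are the conjugates of the closed subgroup generated by $\mu_C$.
\end{proposition}

\begin{proof}
Give $\X$ the log structure defined by $X$ and $S$, and give $X$ the induced log structure. By purity and Abhyankar's lemma, $G_S$ is the Kummer \'etale fundamental group of $\X$ \cite[Theorem~7.6]{illusie}. Since $\X$ is proper over a complete local ring, restriction to $X$ is an equivalence on finite Kummer \'etale covers (see \cite{hoshi}). The Kummer \'etale fundamental group of the complex log scheme $X$ is the profinite completion of the fundamental group of its Kato--Nakayama space (\cite{KN}, \cite{CSST}).

Over a component $E_v$, that space is the unit normal bundle of $E_v$, pulled back to the real oriented blowup of $E_v$ at the points given by the flags at $v$. These pieces are glued along the tori over the nodes, with the two circle factors interchanged. Van Kampen's theorem gives the presentation above. In it, $\gamma_v$ is the loop around $E_v$, and $\mu_h$ is the loop around the divisor that crosses $E_v$ at $h$.
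\end{proof}

For a finitely generated profinite group $H$ and an integer $N\ge1$, let $H(N)$ be the quotient of $H$ by the intersection of its open normal subgroups of index dividing $N$. This is a finite group of exponent dividing $N$. We have $H=\varprojlim_N H(N)$, and $(H(N))(M)=H(M)$ for $M\mid N$. The presentation \eqref{relations} immediately gives:

\begin{lemma}\label{modN}
Let $\Gamma$ and $\Gamma'$ be marked graphs that differ only in their weights, and suppose that corresponding weights are congruent modulo $N$. Then there is an isomorphism $\wh{\pi(\Gamma)}(N)\to\wh{\pi(\Gamma')}(N)$ taking each generator to the generator of the same name.\qed
\end{lemma}

We next recall some toric blowups (see \cite[Sections~2.5 and~2.6]{fulton}). A \emph{chain} is an infinite sequence of vectors $u_j=(p_j,q_j)\in\Z^2$, $j\ge0$, such that
\[
u_0=(1,0),\qquad p_j>0,\qquad \det(u_j,u_{j+1})=1,\qquad q_j/p_j\to\infty .
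\]
The slopes $q_j/p_j$ increase strictly, and there are integers $b_j$ with $u_{j-1}+u_{j+1}=b_ju_j$ for $j\ge1$. Every vector $(1,m)$ with $m\ge0$ occurs in the chain, because a lattice vector strictly between $u_j$ and $u_{j+1}$ has first coordinate at least two.

Let $P$ be a closed point lying on exactly one component $E=E_0$ of $X$. Let $C$ be a regular horizontal curve meeting $E$ transversally at $P$; such curves exist by Lemma~\ref{branches}. Let $f$ and $g$ be local equations of $E$ and $C$. For each $n\geq 1$ with $p_n=1$, the vectors $u_0,\dots,u_n,(0,1)$ form a regular subdivision of the first quadrant, which defines an iterated blowup of $\X$ over $P$. Its exceptional curves $E_1,\dots,E_n$ are rational and form a path from $E$ to the strict transform of $C$. The valuation of $E_j$ is the monomial valuation with $f\mapsto p_j$ and $g\mapsto q_j$. We will use two standard facts.
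\begin{enumerate}
\item[(T1)] We have $E_j^2=-b_j$ for $1\le j<n$, and $u_{n-1}+(0,1)=-E_n^2\,u_n$. The self-intersection number of $E$ decreases by $p_1$.
\item[(T2)] Let $D\neq C$ be a horizontal curve through $P$, let $d=((D\cdot E)_P,(D\cdot C)_P)$, and take $n$ large. If $d$ lies strictly between $u_j$ and $u_{j+1}$, then the strict transform of $D$ passes through $E_j\cap E_{j+1}$. If $d$ is a multiple of $u_j$, then it meets $E_j$ at a point that is not a node, with intersection multiplicity $(D\cdot E)_P/p_j$.
\end{enumerate}

\section{Isomorphisms between absolute Galois groups}\label{sec:iso}

In this section we prove that fields with equivalent skeleta have isomorphic absolute Galois groups (Theorem~\ref{sufficient}). The following lemma is what allows a difference $s$ between two self-intersection numbers to be replaced by differences that are highly divisible.

\begin{lemma}\label{chains}
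Let $s$ be a non-zero integer and let $M$ be a positive multiple of $s$. Then there are chains $(u_j)$ and $(u'_j)$, with associated integers $p_j,b_j$ and $p_j',b'_j$, such that:
\begin{enumerate}
\item\label{ca} $p'_1=p_1+s$, and $p'_j\equiv p_j \pmod s$ for all $j$;
\item\label{cb} $M$ divides $b'_j-b_j$ for all $j\ge 1$, and every $N\ge1$ divides $b_j'-b_j$ for all but finitely many $j$;
\item\label{cc} if $b'_j\ne b_j$, then $p_j\ge2$ and $p'_j\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a vector \emph{positive} if its first coordinate is positive. For $w\in\Z^2$, define $T_w\in\mathrm{SL}_2(\Z)$ by $T_w(z)=z+\det(w,z)\,w$. Put $w_0=(1,0)$ and $A_0(p,q)=(p+sq,q)$. We will construct primitive positive vectors $w_1,w_2,\dots$ of strictly increasing positive slope, together with matrices
\[
A_i=A_{i-1}T_{w_i}^{k_i},\qquad M\cdot i!\mid k_i\qquad(i\ge1),
\]
such that the vectors $w'_i:=A_iw_i$ are positive. Note that $w'_i=A_{i-1}w_i$ for $i\ge1$.

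Suppose that $w_i$ and $A_i$ are given. Let $I$ be the set of real numbers $\theta$ that exceed the slope of $w_i$ and for which $A_i(1,\theta)$ is positive. This is a non-empty open interval, and the slope $\phi(\theta)$ of $A_i(1,\theta)$ is strictly increasing on it, starting from the slope of $w_i'$. If the first coordinate of $A_i(0,1)$ is positive, then $I$ is unbounded. If it is negative, then $I$ is bounded and $\phi$ tends to $+\infty$ at its right end. Choose a rational $\theta\in I$ such that neither $\theta$ nor $\phi(\theta)$ is an integer. In the first case require also that $\theta>i$, and in the second case that $\phi(\theta)>i$. Let $w_{i+1}$ be the primitive positive vector of slope $\theta$, and let $p$ be its first coordinate. Since
\[
A_{i+1}(0,1)=A_i(0,1)+k_{i+1}\,p\,w'_{i+1}
\]
and $w'_{i+1}$ is positive, we can choose a multiple $k_{i+1}$ of $M\cdot(i+1)!$ so that the first coordinate of $A_{i+1}(0,1)$ has sign $(-1)^{i+1}$. The two cases then alternate. Hence the slopes of the $w_i$ and the slopes of the $w'_i$ both increase to infinity.

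Now choose a regular subdivision of each cone $\langle w_i,w_{i+1}\rangle$, and let $u_0,u_1,\dots$ be all the resulting primitive vectors, in order of slope. Put $u'_j=A_iu_j$ if $u_j\in\langle w_i,w_{i+1}\rangle$. This is well defined, and both sequences are chains. Part~(\ref{ca}) holds because $u_1=(p_1,1)$ and $u_1'=A_0u_1$, and because every $A_i$ is congruent to the identity modulo $s$. If $u_j$ is not one of the $w_i$, then $b'_j=b_j$. If $u_j=w_i$ with $i\ge1$, then
\[
u'_{j-1}+u'_{j+1}=A_{i-1}(u_{j-1}+u_{j+1}+k_iu_j)=(b_j+k_i)\,u'_j .
\]
This gives~(\ref{cb}). Part~(\ref{cc}) holds because $w_i$ and $w'_i$ have non-integral slope for $i\ge1$.
\end{proof}

For the rest of this section, assume that $F$ and $F'$ have equivalent skeleta. Objects attached to $F'$ are marked with a prime.

We first choose models $\X$ and $\X'$ whose dual graphs, with their genera, are identified with a single graph $\Gamma_0$. To do this, start with any two models, and subdivide edges until the given homeomorphism of skeleta is an isomorphism of graphs. (If the skeleta are empty, use one vertex of each graph in their place.) Each dual graph is its skeleton with some trees of genus zero vertices attached. By further blowups, attach to each graph copies of the trees of the other.

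A vertex $v$ of $\Gamma_0$ now corresponds to components $E_v$ and $E'_v$. Define its \emph{defect} to be
\[
s_v=(E_v')^2-(E_v)^2 .
\]
We enlarge $\Gamma_0$ by \emph{treating} the vertices of non-zero defect one at a time. Suppose that $v$ is the $m$-th vertex to be treated. Choose a point $P_v\in E_v$ that is not a node, and a regular horizontal curve $C_v$ meeting $E_v$ transversally at $P_v$. Choose $P'_v$ and $C'_v$ in the same way. We call $C_v$ and $C_v'$ \emph{cores}. Apply Lemma~\ref{chains} with $s=s_v$ and $M=|s_v|\cdot m!$, and attach to $v$ an infinite ray $v_1,v_2,\dots$ of vertices of genus zero. Here $v_j$ stands for the $j$-th exceptional curve $E_{v_j}$ over $P_v$ given by the chain $(u_j)$, and for the $j$-th exceptional curve $E'_{v_j}$ over $P'_v$ given by $(u'_j)$. In accordance with (T1), the defect of $v_j$ is defined to be $s_{v_j}=b_j-b_j'$.

Only countably many vertices appear at each step. So we can order the steps in such a way that every vertex of non-zero defect, old or new, is eventually treated. Let $\Gamma_\infty$ be the resulting graph. For a given $N$, all defects on the $m$-th ray are divisible by $N$ if $m\ge N$, and on each earlier ray all but finitely many are. Hence the set of cores
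\[
B_N=\{C_v \mid N\nmid s_v\}
\]
is finite.

Let $\Delta$ be a finite connected subgraph of $\Gamma_\infty$ containing $\Gamma_0$. We define a model $\X_\Delta$ by going through the rays that meet $\Delta$, in the order in which they were attached. If such a ray meets $\Delta$ in $v_1,\dots,v_r$, where $r\geq 1$, we perform the toric blowup over $P_v$ for the least $n>r$ with $p_n=1$. The dual graph of $\X_\Delta$ consists of $\Delta$ and a \emph{tail} $v_{r+1},\dots,v_n$ for each of these rays. The model $\X'_\Delta$ is defined in the same way; its tails may have different lengths. By (T1) and Lemma~\ref{chains}(\ref{ca}), the self-intersection numbers on $\X_\Delta$ and $\X'_\Delta$ satisfy, for $v\in\Delta$,
\begin{equation}\label{defect}
(E'_v)^2-(E_v)^2=
\begin{cases}
0&\text{if a ray is attached to $v$ and $v_1\in\Delta$,}\\
s_v&\text{otherwise.}
\end{cases}
\end{equation}

An \emph{ordinary point} for $F$ is either the node corresponding to an edge of $\Gamma_\infty$, or a closed point of some $E_v$ that is neither such a node nor $P_v$. It \emph{belongs to} $\Delta$ if that edge or vertex lies in $\Delta$. In that case it is a point of $\X_\Delta$, and its local ring does not change when $\Delta$ is enlarged.

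\begin{lemma}\label{ordinary}
A core passes through no ordinary point. Every other horizontal curve passes through exactly one ordinary point.
\end{lemma}

\begin{proof}
The first assertion is clear from the construction, and uniqueness in the second follows from Lemma~\ref{branches}. Let $D$ be a horizontal curve that is not a core. On $\X$ it passes through an ordinary point or through some $P_v$. Whenever it passes through a point $P_v$, fact (T2) shows that it passes through an ordinary point or through $P_{v_j}$ for some $j$. In the latter case $s_{v_j}\ne0$, so $p_j\ge2$ by Lemma~\ref{chains}(\ref{cc}). The intersection multiplicity of $D$ with $E_{v_j}$ at $P_{v_j}$ is then at most half of its intersection multiplicity with $E_v$ at $P_v$. This can happen only finitely many times.
\end{proof}

We now match the ordinary points for $F$ with those for $F'$. Nodes are matched by means of the edges of $\Gamma_\infty$. For each vertex $v$, the remaining ordinary points of $E_v$ are matched with those of $E'_v$ by an arbitrary bijection. For each matched pair $Q,Q'$, fix an isomorphism between the two complete local rings that takes each $E_v$ through $Q$ to $E'_v$. This is possible because both rings are power series rings in two variables over $\C$, in which these components are coordinate axes. By Lemmas~\ref{branches} and~\ref{ordinary}, these isomorphisms and the rule $C_v\mapsto C'_v$ define a bijection
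\[
\cC_F\to\cC_{F'},\qquad C\mapsto C'.
\]
For $S\subset\cC_F$ we write $S'$ for its image.

Say that an isomorphism $G_S(N)\to G'_{S'}(N)$ is \emph{admissible} if, for every divisor $M$ of $N$ and every $C\in S\smallsetminus B_M$, the induced isomorphism $G_S(M)\to G'_{S'}(M)$ takes the inertia groups of $C$ to the inertia groups of $C'$.

\begin{proposition}\label{finitelevel}
Let $N\ge1$. Every finite subset of $\cC_F$ is contained in a finite set $S$ for which there is an admissible isomorphism $G_S(N)\to G'_{S'}(N)$.
\end{proposition}

\begin{proof}
We may assume that the given set $S_0$ contains $B_N$. Choose $\Delta$ so large that $v_1\in\Delta$ for every core $C_v\in S_0$, and that each other curve in $S_0$ passes through an ordinary point belonging to $\Delta$. Let $S$ consist of $S_0$ and of all cores $C_v$ with $v_1\in\Delta$. By \eqref{defect}, the self-intersection numbers on $\X_\Delta$ and $\X'_\Delta$ are congruent modulo $N$ at every vertex of $\Delta$.

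The cores in $S$ meet the last components of the tails transversally. Blow up over the ordinary points through which the other curves of $S$ pass, until the pair becomes good, and perform the corresponding blowups on $\X'_\Delta$. These blowups correspond under the chosen isomorphisms of complete local rings. So they change the two graphs and their weights in the same way, and they do not affect the tails. We obtain two good pairs, whose marked graphs agree outside the tails, except that the weights there agree only modulo $N$.

Next we remove the tails from the presentations. Consider the tail $v_{r+1},\dots,v_n$ that ends at the core $C_v$. Write $\gamma_j$ for $\gamma_{v_j}$, and put $\gamma_{n+1}=\mu_{C_v}$. The edges from $v_r$ to $v_n$ lie in every spanning tree. So the relations at $v_j$, for $r<j\le n$, say that $\gamma_j$ commutes with $\gamma_{j-1}$ and $\gamma_{j+1}$, and that
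\[
\gamma_{j-1}\gamma_{j+1}=\gamma_j^{-e_{v_j}} .
\]
These equations define $\gamma_{r+2},\dots,\gamma_{n+1}$ as words in $\gamma_r$ and $\gamma_{r+1}$. The commutation relations then follow from the relation $[\gamma_r,\gamma_{r+1}]=1$ at $v_r$. Thus the group does not change if we replace the tail by an arrow at $v_r$ with generator $\gamma_{r+1}$. By (T1), the elements $\gamma_r,\dots,\gamma_{n+1}$ satisfy the same recursion as the vectors $u_r,\dots,u_n,(0,1)$. Since $(0,1)=-p_{r+1}u_r+p_ru_{r+1}$, we get
\begin{equation}\label{meridian}
\mu_{C_v}=\gamma_r^{-p_{r+1}}\gamma_{r+1}^{p_r},\qquad\text{and likewise}\qquad
\mu_{C'_v}=(\gamma'_r)^{-p'_{r+1}}(\gamma'_{r+1})^{p'_r}.
\end{equation}

After all tails have been replaced by arrows, the two marked graphs satisfy the hypothesis of Lemma~\ref{modN}. With Proposition~\ref{plumbing}, this gives an isomorphism $G_S(N)\to G'_{S'}(N)$. It takes $\mu_C$ to $\mu_{C'}$ for each $C\in S$ that is not a core. Finally, let $M\mid N$ and let $C_v\in S\smallsetminus B_M$ be a core. Then $M\mid s_v$, so the corresponding exponents in \eqref{meridian} are congruent modulo $M$ by Lemma~\ref{chains}(\ref{ca}). Hence the induced isomorphism $G_S(M)\to G'_{S'}(M)$ takes $\mu_{C_v}$ to $\mu_{C_v'}$.
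\end{proof}

\begin{theorem}\label{sufficient}
If $F$ and $F'$ have equivalent skeleta, then $G_F\cong G_{F'}$.
\end{theorem}

\begin{proof}
Consider the pairs $(N,S)$ in which $S\subset\cC_F$ is finite and contains $B_N$. Write $(M,T)\le(N,S)$ if $M\mid N$ and $T\subseteq S$. This is a directed set, and
\[
G_F=\varprojlim G_S(N),\qquad G_{F'}=\varprojlim G'_{S'}(N).
\]
Let $\Phi(N,S)$ be the finite set of admissible isomorphisms $G_S(N)\to G'_{S'}(N)$.

Suppose that $(M,T)\le(N,S)$. Then $G_T(M)=H(M)$, where $H$ is the quotient of $G_S(M)$ by the inertia groups of the curves in $S\smallsetminus T$; and similarly for $F'$. None of these curves lies in $B_M$. So every element of $\Phi(N,S)$ induces an isomorphism $G_T(M)\to G'_{T'}(M)$, which is again admissible. The sets $\Phi(N,S)$ therefore form an inverse system. By Proposition~\ref{finitelevel} they are non-empty for a cofinal set of pairs, and hence for all pairs. An inverse limit of non-empty finite sets is non-empty, and any element of it is an isomorphism $G_F\to G_{F'}$.
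\end{proof}

\section{The classification of absolute Galois groups}

In this section we prove the converse of Theorem~\ref{sufficient}. Subsection~\ref{ssec:val} recovers the vertical valuations from $G_F$, and Subsection~\ref{ssec:skel} recovers the skeleton and draws some consequences.

All cohomology groups have coefficients in $\Z/2$, and $(f,g)\in H^2(G_F)$ is the symbol of $f,g\in F^\times$. Let $v\in\cD_F$ be defined by a component $E$. Its decomposition group $Z_v$, which is well defined up to conjugacy, is isomorphic to $\wh\Z\times G_{\C(E)}$. By Tsen's theorem, the residue map is an isomorphism
\[
\partial_v\colon H^2(Z_v)\to\C(E)^\times/\C(E)^{\times2}.
\]
The \emph{support} of $\beta\in H^2(G_F)$ is the set $\Supp\beta$ of those $v\in\cD_F$ for which $\beta$ has non-zero restriction to $Z_v$.

\subsection{Supports and vertical valuations}\label{ssec:val}

A \emph{crossing} of a good pair $(\X,S)$ is a singular point of $X\cup\bigcup_{C\in S}C$. The \emph{cell} $[Q]\subset\cD_F$ of a crossing $Q$ consists of the components of $X$ through $Q$ and of the monomial valuations at $Q$, i.e., those obtained by repeatedly blowing up $Q$ and crossings over it. Cells thus correspond to the edges and arrows of $\Gamma(\X,S)$.

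Call a subset of $\cD_F$ \emph{polyhedral} if, for some good pair, it is a union of cells and of components of $X$. It then has this form for every good pair obtained by blowing up and enlarging $S$. Any two good pairs have a common refinement of this kind, so finite unions and finite intersections of polyhedral sets are polyhedral.

\begin{lemma}\label{support}
Let $\beta\in H^2(G_F)$. For every sufficiently fine good pair $(\X,S)$:
\begin{enumerate}
\item\label{sa} $\Supp\beta$ is a union of cells and of components of $X$;
\item\label{sb} for a component $E$ of $X$ with valuation $v$, the residue $\partial_v\beta$ has odd order at a point $Q\in E$ if and only if $Q$ is a crossing with $[Q]\subseteq\Supp\beta$.
\end{enumerate}
Moreover, if $\beta\ne0$ then $\Supp\beta\ne\emptyset$.
\end{lemma}

\begin{proof}
By \cite{merkurjev}, $\beta$ is a sum of symbols. Take any good pair for which the divisors of all their entries are supported on $X$ and $S$. Let $Q\in X$ be a closed point, and let $f,g$ be local parameters at $Q$ that include equations for the components of $X$ and the curves of $S$ through $Q$. Each entry is a unit at $Q$ times a monomial in these equations, and $(f,f)=(g,g)=0$ because $-1$ is a square. So
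\[
\beta=n_Q\,(f,g)+(\text{symbols with an entry in }\cO_{\X,Q}^\times),
\]
where $n_Q\in\Z/2$, and $n_Q=0$ unless $Q$ is a crossing. The residue of $\beta$ along a component through $Q$ has order $n_Q$ at $Q$, modulo $2$.

Let $v\in\cD_F$ be centered at $Q$. Units at $Q$ are squares in the henselization of $F$ at $v$, so $\beta=n_Q(f,g)$ on $Z_v$. If $v$ is monomial, then the residue of $(f,g)$ is a coordinate on the rational curve defining $v$, and so it is not a square. If $v$ is not monomial, then on some toric blowup it is centered at a smooth closed point of the reduced total transform of $fg=0$, and the same computation shows that $(f,g)$ vanishes on $Z_v$. This proves (\ref{sa}) and (\ref{sb}).

If $\Supp\beta$ is empty, then all $n_Q$ vanish. The residue of $\beta$ along each $C\in S$ is then the class of a unit in the complete local ring of $C$, so it is trivial. Thus $\beta$ is unramified on $\X$, and by purity it lies in the Brauer group of $\X$. This group vanishes for a regular surface that is proper, with one-dimensional closed fiber, over a strictly henselian local ring (see \cite[Section~1]{CTOP}). Hence $\beta=0$.
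\end{proof}

\begin{lemma}\label{lattice}
The polyhedral sets are exactly the sets obtained from supports by taking finite unions and finite intersections.
\end{lemma}

\begin{proof}
Supports are polyhedral by Lemma~\ref{support}. After blowing up, every component is the intersection of two cells, and every cell is a union of cells $[Q]$ for which the two prime divisors $D_1,D_2$ through $Q$ meet nowhere else. It suffices to write a cell of this last kind as the intersection of two supports.

Let $\Sigma$ be a finite set of closed points that contains $Q$ and meets every component of $X$. The semi-local ring of $\X$ at $\Sigma$ is regular, hence factorial. Choose equations $f$ and $g$ for $D_1$ and $D_2$ in this ring, and put $\beta_\Sigma=(f,g)$. As in the previous proof, $\Supp\beta_\Sigma$ contains $[Q]$. It contains no other component of $X$, since $f$ and $g$ are units there. It contains no other valuation centered at a point of $\Sigma$: at $Q$ only the monomial valuations occur, and at the other points of $\Sigma$ one of $f,g$ is a unit. Since $\Supp\beta_\Sigma$ is polyhedral, only finitely many closed points of $\X$ are centers of its elements. Adding these to $\Sigma$ gives a finite set $\Sigma_1$ with $\Supp\beta_\Sigma\cap\Supp\beta_{\Sigma_1}=[Q]$.
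\end{proof}

For a valuation $w$ of the algebraic closure $\bar F$, let $Z_w\subseteq G_F$ be its stabilizer. By a theorem of F.~K.~Schmidt, inequivalent rank one valuations $w_1,w_2$ of $\bar F$ satisfy $Z_{w_1}\cap Z_{w_2}=1$ (see \cite[Theorem~4.4.1]{EP}).

\begin{proposition}\label{local}
An isomorphism $\alpha\colon G_F\to G_{F'}$ takes the decomposition groups of vertical valuations onto the decomposition groups of vertical valuations. It thus induces a bijection $\cD_F\to\cD_{F'}$, under which supports correspond to supports and polyhedral sets to polyhedral sets.
\end{proposition}

\begin{proof}
We claim that every closed subgroup $Z\subseteq G_F$ isomorphic to $\wh\Z\times G_{\C(E)}$, for some curve $E$, is contained in the decomposition group of a vertical valuation. Applying the claim for both fields, and using Schmidt's theorem, gives the first assertion and the bijection. The rest then follows from Lemma~\ref{lattice}.

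To prove the claim, choose closed subgroups $T\subset A\subset Z$ such that $T\cong\Z_2$ is central in $Z$ and $A\cong\Z_2^2$. The non-zero class in $H^2(A)$ is the restriction of a class $\beta$ on some open subgroup $H_0\supseteq A$ of $G_F$. Let $\mathcal V$ be the set of valuations of $\bar F$ whose ring dominates $R$. In the constructible topology it is a compact Hausdorff space on which $G_F$ acts continuously. For each open subgroup $H$ with $A\subseteq H\subseteq H_0$, put
\[
\mathcal V_H=\{w\in\mathcal V\mid \beta\text{ is non-zero on }H\cap Z_w\}.
\]
This set is non-empty, by Lemma~\ref{support} applied to the fixed field of $H$. It is also closed. Indeed, if $\beta$ vanishes on $H\cap Z_w$, then it vanishes on an open subgroup $U$ of $H$ containing $H\cap Z_w$. Since $H\smallsetminus U$ is compact, we have $H\cap Z_{w_1}\subseteq U$ for all $w_1$ near $w$.

The sets $\mathcal V_H$ decrease with $H$, so by compactness they have a common point $w$. Then $\beta$ is non-zero on $A\cap Z_w$. The valuation $w$ is non-trivial, and it has rank at most two by Abhyankar's inequality \cite{abhyankar}. We replace it by its rank one coarsening, which can only enlarge $Z_w$. A closed subgroup of $\Z_2^2$ with non-zero $H^2$ is open, so $T\cap Z_w\ne1$. This subgroup is central in $Z$, and hence lies in $Z_{zw}$ for every $z\in Z$. Schmidt's theorem gives $zw=w$. Thus $Z\subseteq Z_w$, and in particular $Z_w$ is not abelian.

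The restriction of $w$ to $F$ has a center on every model. If this center is the generic point of a horizontal curve, then the residue field is isomorphic to $\C((t))$ and $Z_w\cong\wh\Z^2$. If the center is a closed point on every model, then the valuation ring is the union of the local rings in the corresponding infinite sequence of blowups (\cite{abhyankar}; see also \cite[Lemma~2.4]{HHKP} for the semi-global case). Its residue field is then $\C$, so $Z_w$ is a tame inertia group and is again abelian. The only remaining possibility is that $w|_F$ is vertical.
\end{proof}

\subsection{Recovering the skeleton}\label{ssec:skel}

Call a polyhedral set \emph{connected} if it is not the disjoint union of two non-empty polyhedral sets. This holds exactly when the corresponding part of $\Gamma(\X,S)$ is connected. For distinct $v,w\in\cD_F$, an \emph{arc} from $v$ to $w$ is a minimal connected polyhedral set containing $v$ and $w$. The arcs are exactly the unions of cells along simple paths in the dual graphs of models. By Proposition~\ref{local}, an isomorphism of absolute Galois groups takes arcs to arcs.

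\begin{theorem}\label{main}
Let each of $F$ and $F'$ be a finite extension of $\C((x,y))$ or of $\C((t))(x)$. Then $G_F\cong G_{F'}$ if and only if the skeleta of $F$ and $F'$ are equivalent.
\end{theorem}

\begin{proof}
One implication is Theorem~\ref{sufficient}. For the other, let $\alpha\colon G_F\to G_{F'}$ be an isomorphism, and write $\alpha$ also for the induced bijection $\cD_F\to\cD_{F'}$.

We first show that $\alpha$ preserves the genus. Let $v\in\cD_F$ be defined by a component $E$ of genus $g$. The restriction $H^2(G_F)\to H^2(Z_v)$ is surjective, as one sees from the symbols of a uniformizer with units at $v$. Consider the classes $\beta\in H^2(G_F)$ whose support contains no arc starting at $v$. By Lemma~\ref{support}, these are the classes for which $\partial_v\beta$ has even order at every point of $E$. Their image in $H^2(Z_v)$ is therefore isomorphic to the $2$-torsion of $\mathrm{Pic}(E)$, and has order $2^{2g}$. This description is preserved by $\alpha$.

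Now fix a model $\X$ of $F$. Each edge of $\Gamma(\X)$ gives an arc. The images of these arcs under $\alpha$ are arcs, and they meet one another in the same pattern as the edges do. Choose a model $\X'$ of $F'$ on which the images of the vertices are components and the images of the edges are simple paths. Together they form a subgraph $\Gamma^*\subseteq\Gamma(\X')$ that is a subdivision of $\Gamma(\X)$, with the same genera.

It follows that the first Betti number of $\Gamma(\X)$ is at most that of $\Gamma(\X')$, and by symmetry the two are equal. So the connected subgraph $\Gamma^*$ contains all cycles of $\Gamma(\X')$. It also contains all vertices of positive genus, because $\alpha$ preserves the genus and a vertical valuation of positive genus appears on every model. Hence the skeleton of $\Gamma(\X')$ is the skeleton of $\Gamma^*$, which is equivalent to that of $\Gamma(\X)$.
\end{proof}

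\begin{corollary}\label{rational}
We have $G_F\cong G_{\C((x,y))}$ if and only if the closed fiber of a model of $F$ is a tree of rational curves. In particular $G_{\C((x,y))}\cong G_{\C((t))(x)}$. This group is a semi-direct product of $\wh\Z$ with a normal subgroup that is free profinite of rank $2^{\aleph_0}$.
\end{corollary}

\begin{proof}
The condition says that the skeleton is empty. Both $\C((x,y))$ and $\C((t))(x)$ have a model whose closed fiber is a projective line. The surjection $G_{\C((t))(x)}\to G_{\C((t))}\cong\wh\Z$ splits, and its kernel is free of rank $2^{\aleph_0}$ by \cite{douady}.
\end{proof}

\begin{corollary}\label{many}
For every $F$ there are infinitely many pairwise non-isomorphic finite extensions $F'$ of $\C((x,y))$ with $G_{F'}\cong G_F$.
\end{corollary}

\begin{proof}
We first note that the abstract field $F$ determines the ring $R$. An element of $F^\times$ that is an $n$-th power for all $n$ has trivial divisor on a model, so it lies in $R^\times$. Conversely, $R^\times$ is divisible by Hensel's lemma. Finally, the local ring $R$ is generated by its units.

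Now take the dual graph of a model of $F$, with its genera, and give every vertex the weight $-m$. For large $m$ the intersection form is negative definite. By plumbing and Grauert's contraction criterion \cite{grauert}, this is the graph of the minimal resolution of a normal surface singularity. Let $R_m$ be its complete local ring. These rings are pairwise non-isomorphic, since the weights are determined by the ring. So their fraction fields are pairwise non-isomorphic, and each has the same skeleton as $F$.
\end{proof}

\begin{example}
Let $F=\Frac\bigl(\C[[x,y,z]]/(x^2+y^3+z^5)\bigr)$. Its resolution graph is a tree of rational curves, so $G_F\cong G_{\C((x,y))}$. The quotient of $G_F$ by the inertia groups of all horizontal curves is the binary icosahedral group, whereas the same quotient for $\C((x,y))$ is trivial. So no isomorphism between these two groups respects the inertia groups of horizontal curves, although every isomorphism respects the decomposition groups of vertical valuations.
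\end{example}

It would be interesting to know what happens for finite extensions of $k((x,y))$ when $k$ is finite, or algebraically closed of positive characteristic; in particular, whether wild ramification allows the perfect closure of the field to be recovered.

\begin{thebibliography}{99}

\bibitem{abhyankar}
S.~S. Abhyankar, On the valuations centered in a local domain, Amer. J. Math. 78 (1956), 321--348.

\bibitem{bogomolov}
F.~A. Bogomolov, On two conjectures in birational algebraic geometry, in: \emph{Algebraic geometry and analytic geometry (Tokyo, 1990)}, Springer, 1991, 26--52.

\bibitem{BT}
F.~Bogomolov and Y.~Tschinkel, Reconstruction of function fields, Geom. Funct. Anal. 18 (2008), 400--462.

\bibitem{CSST}
D.~Carchedi, S.~Scherotzke, N.~Sibilla, and M.~Talpo, Kato--Nakayama spaces, infinite root stacks and the profinite homotopy type of log schemes, Geom. Topol. 21 (2017), 3093--3158.

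\bibitem{CTOP}
J.-L. Colliot-Th\'el\`ene, M.~Ojanguren, and R.~Parimala, Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes, in: \emph{Algebra, arithmetic and geometry (Mumbai, 2000)}, Tata Inst. Fund. Res. Stud. Math. 16 (2002), 185--217.

\bibitem{douady}
A.~Douady, D\'etermination d'un groupe de Galois, C. R. Acad. Sci. Paris 258 (1964), 5305--5308.

\bibitem{EP}
A.~J. Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem{fulton}
W.~Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Stud. 131, Princeton Univ. Press, 1993.

\bibitem{funar}
L.~Funar, Torus bundles not distinguished by TQFT invariants, Geom. Topol. 17 (2013), 2289--2344.

\bibitem{grauert}
H.~Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, Math. Ann. 146 (1962), 331--368.

\bibitem{GM}
A.~Grothendieck and J.~P. Murre, \emph{The tame fundamental group of a formal neighbourhood of a divisor with normal crossings on a scheme}, Lecture Notes in Math. 208, Springer, 1971.

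\bibitem{HHKP}
D.~Harbater, J.~Hartmann, V.~Karemaker, and F.~Pop, A comparison between obstructions to local-global principles over semi-global fields, arXiv preprint, 2019.

\bibitem{HS}
D.~Harbater and K.~F. Stevenson, Local Galois theory in dimension two, Adv. Math. 198 (2005), 623--653.

\bibitem{hempel}
J.~Hempel, Some 3-manifold groups with the same finite quotients, arXiv:1409.3509.

\bibitem{hoshi}
Y.~Hoshi, The exactness of the log homotopy sequence, Hiroshima Math. J. 39 (2009), 61--121.

\bibitem{illusie}
L.~Illusie, An overview of the work of K.~Fujiwara, K.~Kato, and C.~Nakayama on logarithmic \'etale cohomology, Ast\'erisque 279 (2002), 271--322.

\bibitem{KN}
K.~Kato and C.~Nakayama, Log Betti cohomology, log \'etale cohomology, and log de Rham cohomology of log schemes over $\mathbb{C}$, Kodai Math. J. 22 (1999), 161--186.

\bibitem{lipman}
J.~Lipman, Desingularization of two-dimensional schemes, Ann. of Math. 107 (1978), 151--207.

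\bibitem{liu}
Q.~Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford Univ. Press, 2002.

\bibitem{merkurjev}
A.~S. Merkurjev, On the norm residue symbol of degree 2, Dokl. Akad. Nauk SSSR 261 (1981), 542--547.

\bibitem{mumford}
D.~Mumford, The topology of normal singularities of an algebraic surface and a criterion for simplicity, Publ. Math. IH\'ES 9 (1961), 5--22.

\bibitem{neukirch}
J.~Neukirch, Kennzeichnung der $p$-adischen und der endlichen algebraischen Zahlk\"orper, Invent. Math. 6 (1969), 296--314.

\bibitem{neumann}
W.~D. Neumann, A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves, Trans. Amer. Math. Soc. 268 (1981), 299--344.

\bibitem{pop94}
F.~Pop, On Grothendieck's conjecture of birational anabelian geometry, Ann. of Math. 139 (1994), 145--182.

\bibitem{pop12}
F.~Pop, On the birational anabelian program initiated by Bogomolov I, Invent. Math. 187 (2012), 511--533.

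\bibitem{uchida}
K.~Uchida, Isomorphisms of Galois groups, J. Math. Soc. Japan 28 (1976), 617--620; Isomorphisms of Galois groups of algebraic function fields, Ann. of Math. 106 (1977), 589--598.

\bibitem{wilkes}
G.~Wilkes, Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds, J. Algebra 502 (2018), 538--587.

\end{thebibliography}

\end{document}
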